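# Large negative values in the Dirichlet divisor problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hardy proved in 1916 that the error term $\Delta(x)$ in the divisor problem takes positive values larger than $(x\log x)^{1/4}$. For negative values, the best result, from 1967, gains less than any power of $\log x$ over $x^{1/4}$. We prove that
$$\Delta(x)=\Omega_-\big((x\log x)^{1/4}(\log\log x)^{0.0646}\big).$$
The powers of $x$ and $\log x$ are conjecturally optimal. We prove the same bound for the error term in the mean square of $\zeta(\frac12+it)$, and an analogous bound in the Piltz problem for three factors.

## 1. Introduction

Write $\log_j$ for the $j$-fold iterated logarithm, and let
$$\Delta_k(x)=\sum_{n\le x}d_k(n)-\operatorname*{Res}_{s=1}\zeta(s)^k\frac{x^s}{s},\qquad \Delta=\Delta_2,$$
$$E(x)=\int_0^x|\zeta(\tfrac12+it)|^2\,dt-x\log\frac{x}{2\pi}-(2\gamma-1)x .$$
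As usual, $f=\Omega_+(g)$ means $\limsup f/g>0$, and $f=\Omega_-(g)$ means $\liminf f/g<0$.

### Previous results

Hardy [7] proved that $\Delta(x)=\Omega_+((x\log x)^{1/4}\log_2x)$ and $\Delta(x)=\Omega_-(x^{1/4})$. Hafner [4] improved the first bound. Soundararajan [19] and later authors (see [13]) found larger values of undetermined sign. Recently Lamzouri [11] proved
$$\Delta(x)=\Omega_+\big((x\log x)^{1/4}(\log_2x)^{\frac34(2^{4/3}-1)}\big).\tag{1}$$
This is conjectured to be the maximal order of $|\Delta(x)|$; see [11, 19].

Much less was known about negative values. After work of Ingham [8] and Gangadharan [3], Corrádi and Kátai [2] proved in 1967 that
$$\Delta(x)=\Omega_-\Big(x^{1/4}\exp\big(c(\log_2x)^{1/4}(\log_3x)^{-3/4}\big)\Big).\tag{2}$$
This has remained the record; see [11, §1].

Hafner and Ivić [6] proved (2) for $E(x)$. The later bounds for $E(x)$ in [12, 13] do not determine the sign.

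Szegő and Walfisz [20] proved that $\Delta_k(x)=\Omega_\pm((x\log x)^{(k-1)/2k}(\log_2x)^{k-1})$ for $k\ge4$. For $k=2,3$ their theorem, like Hafner's refinement [5], gives only $\Omega_+$. Redmond [16] extended the method of [2] to the Piltz problem, and [10, 17] contain recent work on it. To my knowledge, no $\Omega_-$ bound for $\Delta_3$ gaining a power of $\log x$ was known.

### New results

For $k\in\{2,3\}$, the function
$$h(\rho)=\rho\big(1+\log(k/\rho)\big)$$
increases from $0$ to $k$ on $(0,k]$. Let $\rho_k\in(0,k)$ solve $h(\rho_k)=k-1$, and put
$$\kappa_k=k-2+\frac{k-1}{2k}\,(\rho_k\log k-k+2).$$
Numerically, $\rho_2=0.3733\ldots$, $\kappa_2=0.0646\ldots$, $\rho_3=0.9137\ldots$ and $\kappa_3=1.0012\ldots$.

**Theorem 1.** *Let $k\in\{2,3\}$, $\kappa<\kappa_k$ and $\varepsilon>0$. For every sufficiently large $X$ there is $x\in[X,X^{1+\varepsilon}]$ with*
$$\Delta_k(x)\le-(x\log x)^{(k-1)/2k}(\log_2x)^{\kappa}.$$

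**Theorem 2.** *Let $\kappa<\kappa_2$ and $\varepsilon>0$. For every sufficiently large $X$ there is $x\in[X,X^{1+\varepsilon}]$ with*
$$E(x)\le-(x\log x)^{1/4}(\log_2x)^{\kappa}.$$

In particular, $\liminf\Delta(x)/(x\log x)^{1/4}=-\infty$. Together with [20], Theorem 1 gives
$$\Delta_k(x)=\Omega_\pm\big((x\log x)^{(k-1)/2k}\big)\qquad\text{for every }k\ge2 .$$

Our exponent of $\log_2x$ for $\Delta$ is smaller than the one in (1), and we do not claim that it is sharp. We also do not improve the analogue of (2) in the circle problem. The remark after Lemma 1 explains why.

### Method

One step of our proof resembles the approach of Zhai [22, §§6.2–6.4] to Weyl's law on Heisenberg manifolds. He replaces the error term by a long Voronoï-type series and integrates products of a short part against the whole series. Exact relations among the square roots give the main term, and the other terms are controlled by the spacing of sums of square roots.

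Zhai uses a fixed number of factors. We use a Riesz product with nearly $\log x$ factors (Lemma 3). This gives large negative values if many of the frequencies are independent in a quantitative sense.

We cannot prove that independence. Instead we show that, if it fails, the series has an unusually small almost-period $t_0$ (Lemma 2). Just to the left of $t_0$ the leading term of the series vanishes, and the next term is large and negative (Lemma 1). So both alternatives give negative values.

Evaluating the series near an almost-period goes back to [7, 20]. Selecting frequencies by their number of prime factors is due to Hafner [4]. Product weights are used for positive values in [11].

## 2. Reduction to a trigonometric series

Fix $k\in\{2,3\}$ and set
$$\alpha=\frac{k-1}{2k},\qquad\sigma=\frac{k-1}2,\qquad\phi=\frac{(k-3)\pi}4,\qquad\lambda_n=n^{1/k}.$$
Call a real sequence $a(n)$ *admissible* if $|a(n)|=d_k(n)$ and
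$$\sum_{n\le y}a(n)=\int_0^yP(\log w)\,dw+O(y^{4/5})\qquad(y\ge1),\tag{3}$$
where $P$ is a real polynomial of degree $k-1$ with positive leading coefficient.

The sequence $d_k(n)$ is admissible by the elementary bounds for $\Delta_k$. For $k=2$, so is $(-1)^nd(n)$. Indeed, its Dirichlet series is $\zeta(s)^2(-1+4\cdot2^{-s}-2\cdot4^{-s})$, and the last factor equals $1/2$ at $s=1$.

Define
$$G_N(t)=\sum_{n\ge1}a(n)\,n^{\alpha-1}e^{-(n/N)^{2/k}}\cos(\lambda_nt+\phi).$$

**Proposition.** *Let $a$ be admissible, $\kappa<\kappa_k$ and $\varepsilon>0$. For all large $T$ there are $t\in[T/2,T^{1+\varepsilon}]$ and $N\in[(\log T)^{1/2},(\log T)^2]$ such that*
$$G_N(t)\le-(\log T)^\alpha(\log_2T)^\kappa .$$

We first deduce the theorems. In both cases, apply the Proposition with $T=100X^{1/k}$, with $\varepsilon/2$ in place of $\varepsilon$, and with some $\kappa'\in(\kappa,\kappa_k)$ in place of $\kappa$. Put $A=(\log T)^\alpha(\log_2T)^{\kappa'}$. The letter $c$ denotes positive constants.

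*Proof of Theorem 1.* Take $a=d_k$. Proposition 4 of [19], with its parameter $N$ replaced by $\pi^kN$, gives for $y,N\ge2$
$$\sqrt\pi\,N^{1/k}\int_{\mathbb R}\Delta_k(y^ke^{u/y})\,e^{-\pi^2N^{2/k}u^2}du=\frac{y^\sigma}{\pi\sqrt k}\,G_N(2\pi ky)+O(y^{\sigma-1/10}N).$$
Take $y=t/(2\pi k)$. The right side is at most $-cy^\sigma A$. The weight on the left is a probability density. Since $\Delta_k(x)\ll1+x$, the range $|u|>y$ contributes $o(1)$.

Hence $\Delta_k(x)\le-cx^\alpha A$ for some $x\in[y^k/e,ey^k]\subset[X,X^{1+\varepsilon}]$. Since $\kappa'>\kappa$, the theorem follows. ∎

*Proof of Theorem 2.* Take $k=2$ and $a(n)=(-1)^nd(n)$. Put
$$B(t)=\int_0^{t^2/8\pi}(E(x)-\pi)\,dx,\qquad S(t)=\sum_{n\ge1}a(n)n^{-5/4}\sin(\sqrt n\,t-\pi/4).$$
The formula of Hafner and Ivić [6] (see also [9, (1.7)]) states that
$$B(t)=\tfrac12(t/2\pi)^{3/2}S(t)+O(t^{4/3}\log t).$$
Let $g(v)=\sqrt{N/4\pi}\,e^{-Nv^2/4}$, so that $\int g(v)e^{i\lambda v}dv=e^{-\lambda^2/N}$. The series $S$ converges absolutely, and termwise integration gives $-\int_{\mathbb R}S(t+v)g'(v)\,dv=G_N(t)$.

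We have $\int_{\mathbb R}|g'|\ll\sqrt N$ and $\int_{|v|>1}|g'|=2g(1)$. Integration by parts therefore yields
$$\int_{-1}^1B'(t+v)g(v)\,dv=\tfrac12(t/2\pi)^{3/2}G_N(t)+O\big(\sqrt N\,t^{4/3}\log t+t^{3/2}\sqrt N e^{-N/4}\big).$$
The error is $o(t^{3/2})$. So $B'(t+v)\le-ct^{3/2}A$ for some $|v|\le1$. Since $B'(s)=\frac s{4\pi}(E(s^2/8\pi)-\pi)$, the theorem follows with $x=(t+v)^2/8\pi$. ∎

The proof of the Proposition uses two further standard facts.

First, the numbers $\lambda_q$, as $q$ runs over the $k$-free positive integers, are linearly independent over $\mathbb Q$ (Besicovitch [1]).

Second, let $f$ be multiplicative, with $0\le f\le d_3^2$ and $f(p)=\theta>0$ at every prime. Then $\sum_{n\le y}f(n)\ll y(\log2y)^{\theta-1}$; see [21, Ch. III.3]. By partial summation, for fixed $b,c>0$,
$$\sum_{n\ge1}f(n)\,n^{b-1}e^{-c(n/N)^{2/k}}\ll N^b(\log N)^{\theta-1}.\tag{4}$$

## 3. The series just to the left of the origin

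**Lemma 1.** *Let $N$ be large and $U=\log_2N$. Then*
$$G_N(-UN^{-1/k})\le-cN^\alpha(\log N)^{k-2}U^{-\sigma}.$$

*Proof.* The left side equals $\sum a(n)F(n)$, where
$$F(y)=y^{\alpha-1}e^{-v^2}\cos(Uv-\phi),\qquad v=(y/N)^{1/k}.$$
We have $F'(y)\ll Uy^{\alpha-2}e^{-v^2/2}$ and $\alpha>1/5$. By (3) and partial summation, the sum is
$$kN^\alpha\int_0^\infty v^{\sigma-1}P(\log N+k\log v)\,e^{-v^2}\cos(Uv-\phi)\,dv+O(UN^{\alpha-1/5}).$$
Since $\deg P=k-1\le2$, the integral equals
$$P(\log N)I_0+kP'(\log N)I_1+O\big((\log N)^{k-3}\big),\tag{5}$$
where
$$I_j=\operatorname{Re}\Big(e^{-i\phi}\int_0^\infty v^{\sigma-1}(\log v)^je^{-v^2+iUv}\,dv\Big).$$

Move the path to the segment $[0,iU/2]$ followed by the ray $iU/2+[0,\infty)$. On the ray, $v=w+iU/2$ gives $-v^2+iUv=-w^2-U^2/4$. So the ray contributes $O(Ue^{-U^2/4})$.

On the segment put $v=iw$. Since $\pi\sigma/2-\phi=\pi/2$, the segment contributes
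$$\operatorname{Re}\Big(i\int_0^{U/2}w^{\sigma-1}\Big(\log w+\frac{i\pi}2\Big)^je^{w^2-Uw}\,dw\Big).$$
For $j=0$ this vanishes. For $j=1$ it equals
$$-\frac\pi2\int_0^{U/2}w^{\sigma-1}e^{w^2-Uw}\,dw\le-\frac\pi{2e}\int_0^{1/U}w^{\sigma-1}dw=-\frac{\pi}{2e\sigma}U^{-\sigma}.$$

Now $(\log N)Ue^{-U^2/4}=o(U^{-\sigma})$ and $P'(\log N)\ge c(\log N)^{k-2}$. So the second term of (5) dominates, and the lemma follows. ∎

**Remark.** The negative term comes from $P'$, that is, from the growth of the mean value of $a(n)$. The coefficients $r(n)$ in the circle problem have constant mean value, so this term is absent there.

## 4. Independence or a small almost-period

Call real numbers $\nu_1,\dots,\nu_D$ *$\delta$-dissociated* if $|\sum z_j\nu_j|\ge\delta$ for every nonzero $z\in\{0,\pm1\}^D$.

The next lemma is a form of Dirichlet's approximation theorem. Its cost depends mainly on the size of the largest dissociated subfamily, and only weakly on the total number of frequencies. For related results with exact relations, see Shkredov [18]. The proof uses minimal representations, as in Nathanson and Ruzsa [15], and random weights, as in the isolation lemma [14].

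**Lemma 2.** *Let $\nu=(\nu_1,\dots,\nu_R)\in\mathbb R^R$ and $T\ge1$. Let $m\ge1$ and $1\le D\le R$ be integers. Put*
$$Q=(5mR/D)^{2D},\qquad\delta=(TQ^5)^{-1}.$$
*Then at least one of the following holds.*

*(a) Some $D$ coordinates of $\nu$ are $\delta$-dissociated.*

*(b) There is $t_0\in[T,TQ^2]$ with $\displaystyle\sum_{j=1}^R|e^{i\nu_jt_0}-1|^2\le\frac{8\log Q}m$.*

*Proof.* Assume that (a) fails. Note that $Q\ge25$ and $Q\ge4mR$.

*Step 1: choice of weights.* Let $Z$ be the set of nonzero $z\in\{0,\pm1\}^R$ with at most $D$ nonzero entries. Then $|Z|\le\binom RD3^D\le Q$.

Choose $w$ uniformly in $[1,2]^R$. For each $z\in Z$, the probability that $|w\cdot z|\le1/(4Q)$ is at most $1/(2Q)$. So we can fix $w$ with
$$|w\cdot z|>\frac1{4Q}\qquad\text{for all }z\in Z.\tag{6}$$

*Step 2: sparse representatives.* For $y\in\{0,\dots,m\}^R$, let $x=x(y)\in\mathbb Z_{\ge0}^R$ minimise
$$\Phi_y(x)=w\cdot x+TQ^3\,|\nu\cdot(x-y)|.$$
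A minimum exists because $\Phi_y(x)\ge\sum x_j$. Comparison with $\Phi_y(y)\le2mR$ gives
$$\sum_jx_j\le2mR,\qquad|\nu\cdot(x-y)|\le\frac1{2TQ^2}.\tag{7}$$

We claim that $x$ has fewer than $D$ nonzero entries. Otherwise, since (a) fails, there is $z\in Z$, supported within the support of $x$, with $|\nu\cdot z|<\delta$. By (6), after changing the sign of $z$ if necessary, $w\cdot z>1/(4Q)$. Then $x-z\in\mathbb Z^R_{\ge0}$ and
$$\Phi_y(x-z)\le\Phi_y(x)-\frac1{4Q}+\frac1{Q^2}<\Phi_y(x),$$
a contradiction.

Consequently the number of possible values of $x(y)$ is at most
$$\binom RD\binom{2mR+D}D\le\Big(\frac{eR}D\Big)^D\Big(\frac{3emR}D\Big)^D\le Q .$$

*Step 3: Fourier transform.* Let $y,y'$ be random vectors whose $2R$ coordinates are independent and binomial with parameters $(m,1/2)$. Put $\xi=\nu\cdot(y-y')$ and $T_1=TQ^2$.

By Cauchy–Schwarz, $x(y)=x(y')$ with probability at least $1/Q$. In that event, (7) gives $|\xi|\le1/T_1$. The characteristic function of $\xi$ is
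$$\chi(t)=\prod_j\cos^{2m}(\nu_jt/2)\le\exp\Big(-\frac m4\sum_j|e^{i\nu_jt}-1|^2\Big).\tag{8}$$
Moreover,
$$\frac1{T_1}\int_{-T_1}^{T_1}\Big(1-\frac{|t|}{T_1}\Big)\chi(t)\,dt=\mathbb E\Big(\frac{\sin(T_1\xi/2)}{T_1\xi/2}\Big)^2\ge\frac{0.9}Q .$$
The range $|t|\le T$ contributes at most $2/Q^2$. The weight has total mass $1$, and $\chi$ is even. So $\chi(t_0)\ge1/(2Q)\ge Q^{-2}$ for some $t_0\in[T,T_1]$. Now (8) gives (b). ∎

## 5. Negative values from a dissociated set

The difficulty in the next lemma is that the Riesz product may also correlate with frequencies outside $\mathcal D$. We exclude short approximate relations by algebra, and bound the total weight of the long ones by dissociation.

**Lemma 3.** *Let $N$ be large and $0<\delta\le\exp(-N^{2/3})$. Let $\mathcal D$ be a set of $D$ $k$-free integers in $[1,N]$ such that $(\lambda_q)_{q\in\mathcal D}$ is $\delta$-dissociated. Put $W=2^DN/\delta$. Then for some $t\in[W,2W]$,*
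$$G_N(t)\le-\frac1{12}\sum_{q\in\mathcal D}d_k(q)q^{\alpha-1}+O(1).$$

*Proof.* Write $\langle\cdot\rangle$ for the average over $[W,2W]$. For $z\in\{0,\pm1\}^{\mathcal D}$, let $|z|$ be the number of nonzero entries, and put $z\cdot\lambda=\sum z_q\lambda_q$. With $\epsilon_q=\operatorname{sgn}a(q)$, define
$$\Pi(t)=\prod_{q\in\mathcal D}\Big(1-\frac{\epsilon_q}2\cos(\lambda_qt+\phi)\Big)=\sum_z\gamma_ze^{i(z\cdot\lambda)t}.$$
Then $\Pi>0$, $|\gamma_z|=4^{-|z|}$ and $\sum|\gamma_z|\le2^D$. Since $|\langle e^{i\theta t}\rangle|\le2/(W|\theta|)$, dissociation gives
$$\langle\Pi\rangle=1+O(1/N).\tag{9}$$

Fix $n\le N^2$. Put $\theta_z=z\cdot\lambda-\lambda_n$ and $J=\lfloor\frac12\log N\rfloor$. We have
$$\langle\Pi(t)\cos(\lambda_nt+\phi)\rangle=\operatorname{Re}\sum_z\gamma_ze^{-i\phi}\langle e^{i\theta_zt}\rangle .$$
Split the sum into three parts.

*(i) Terms with $|\theta_z|\ge\delta/2$.* These contribute $O(2^D/(W\delta))=O(1/N)$.

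*(ii) Terms with $|\theta_z|<\delta/2$ and $|z|>J$.* Each $z$ has exactly $2^{D-|z|}$ representations $z=y-y'$ with $y,y'\in\{0,1\}^{\mathcal D}$. For each $y'$, dissociation allows at most one $y$ with $|\theta_{y-y'}|<\delta/2$. Therefore
$$\sum_{|\theta_z|<\delta/2}2^{-|z|}\le1 .$$
So these terms contribute at most $2^{-J}\ll N^{-0.34}$ in absolute value.

*(iii) Terms with $|\theta_z|<\delta/2$ and $|z|\le J$.* Here $\theta_z$ is an algebraic integer of degree at most $k^{J+1}\le3N^{0.55}$. Its conjugates have modulus at most $(J+1)N\le N^2$. If $\theta_z\ne0$, its norm is at least $1$ in absolute value, and so
$$|\theta_z|\ge\exp(-6N^{0.55}\log N)>\delta .$$
Hence $\theta_z=0$.

Write $n=qr^k$ with $q$ $k$-free, so that $\lambda_n=r\lambda_q$. By Besicovitch's theorem, $\theta_z=0$ holds exactly when $n\in\mathcal D$ and $z$ is the unit vector at $n$. In that case $\gamma_ze^{-i\phi}=-\epsilon_n/4$.

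Thus, uniformly for $n\le N^2$,
$$\langle\Pi(t)\cos(\lambda_nt+\phi)\rangle=-\frac{\epsilon_n}4\mathbf 1_{n\in\mathcal D}+O(N^{-0.34}).$$
By (4), the absolute values of the coefficients of $G_N$ sum to $O(N^{1/3}\log^2N)$. Those with $n>N^2$ sum to $o(1)$. Hence
$$\langle\Pi G_N\rangle=-\frac14\sum_{q\in\mathcal D}d_k(q)q^{\alpha-1}e^{-(q/N)^{2/k}}+O(1).$$
The minimum of $G_N$ on $[W,2W]$ is at most $\langle\Pi G_N\rangle/\langle\Pi\rangle$. The lemma now follows from (9), since $q\le N$ and $4e<12$. ∎

## 6. Proof of the Proposition

Fix $\rho\in(0,\rho_k)$ so close to $\rho_k$ that
$$\kappa^*:=k-2+\alpha(\rho\log k-k+2)>\kappa .$$
Put
$$M=\log T,\qquad L=\log M,\qquad\ell=\log L,\qquad N=ML^{\rho\log k-k+2},\qquad N_1=N\ell^k .$$
For large $T$ we have $M/L\le N\le N_1\le ML$. Also $N^\alpha L^{k-2}=M^\alpha L^{\kappa^*}$. It therefore suffices to find $t\in[T/2,T^{1+o(1)}]$ such that
$$\min\big(G_N(t),G_{N_1}(t)\big)\le-cN^\alpha L^{k-2}\ell^{-4}.\tag{10}$$

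Let $\omega(q)$ be the number of distinct prime factors of $q$, and let
$$\mathcal S=\{q\le N_1:\ q\text{ is $k$-free},\ \omega(q)\ge\rho\ell\}.$$
Apply Lemma 2 with
$$R=\lceil ML\rceil,\qquad D=\lfloor M/\ell^2\rfloor,\qquad m=\lceil L^{30}\rceil .$$
The vector $\nu$ consists of the $\lambda_q$ with $q\in\mathcal S$, padded with zeros to length $R$. Here
$$\log Q\ll D\ell\ll M/\ell,$$
so $Q=T^{o(1)}$.

### Case (a)

A dissociated family contains no zero. So we obtain a set $\mathcal D\subset\mathcal S$ of size $D$ whose frequencies are $\delta$-dissociated, where $\delta=(TQ^5)^{-1}\le e^{-M}\le\exp(-N_1^{2/3})$.

Apply Lemma 3 with $N_1$ in place of $N$. Then $T\le W\le T^{1+o(1)}$. For $q\in\mathcal D$ we have
$$d_k(q)\ge k^{\omega(q)}\ge L^{\rho\log k},\qquad q^{\alpha-1}\ge N_1^{\alpha-1}\ge N^{\alpha-1}\ell^{-2}.$$
Therefore
$$\sum_{q\in\mathcal D}d_k(q)q^{\alpha-1}\gg ML^{\rho\log k}N^{\alpha-1}\ell^{-4}=N^\alpha L^{k-2}\ell^{-4},$$
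and (10) follows.

### Case (b)

Put $\beta_n=|e^{i\lambda_nt_0}-1|$. For large $T$ we have $8\log Q\le M$, and so
$$\sum_{q\in\mathcal S}\beta_q^2\le ML^{-30}.\tag{11}$$
We show that $t_0$ is an almost-period of $G_N$.

Let $b_n=d_k(n)n^{\alpha-1}e^{-(n/N)^{2/k}}$. If $n=qr^k$ with $q$ $k$-free, then
$$b_n\le b_q\,d_k(r^k)\,r^{-3/2},\qquad\beta_n\le\min(2,r\beta_q)\le2(r\beta_q)^{1/3}.$$
The series $\sum_r d_k(r^k)r^{-7/6}$ converges. So, uniformly for real $v$,
$$|G_N(t_0+v)-G_N(v)|\le\sum_nb_n\beta_n\ll\sum_{q\ k\text{-free}}b_q\,\beta_q^{1/3}.\tag{12}$$
Every $k$-free $q$ lies in one of the following four classes. We bound the contribution of each using (4) and $\beta_q\le2$.

*Class 1: $q>N_1$.* Here $(q/N)^{2/k}\ge\ell^2$. The contribution is $\ll e^{-\ell^2/2}N^\alpha L^{k-1}\ll N^\alpha L^{-1}$.

*Class 2: $\omega(q)<\rho\ell$.* Since $\rho<k$, the contribution is
$$\ll(k/\rho)^{\rho\ell}\sum_nb_n(\rho/k)^{\omega(n)}\ll N^\alpha L^{\rho\log(k/\rho)+\rho-1}=N^\alpha L^{h(\rho)-1}.$$
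Here $h(\rho)-1<k-2$, because $\rho<\rho_k$.

*Class 3: $q\in\mathcal S$ and $\beta_q\le L^{-6}$.* The contribution is at most $L^{-2}\sum b_n\ll N^\alpha L^{k-3}$.

*Class 4: $q\in\mathcal S$ and $\beta_q>L^{-6}$.* By (11), there are at most $ML^{-18}\le NL^{-17}$ such $q$. Since $5\alpha>1$ and $k^{5/4}<4$, (4) gives
$$\sum_n b_n^{5/4}\ll N^{(5\alpha-1)/4}L^3 .$$
By Hölder's inequality, the contribution is
$$\ll(NL^{-17})^{1/5}\big(N^{(5\alpha-1)/4}L^3\big)^{4/5}=N^\alpha L^{-1}.$$

Substituting these bounds in (12), we obtain, for some fixed $\eta>0$,
$$\sup_v|G_N(t_0+v)-G_N(v)|\ll N^\alpha L^{k-2-\eta}.$$
Take $v=-N^{-1/k}\log_2N$ and $t=t_0+v$, so that $t\in[T/2,TQ^2]$. Since $\log N\sim L$ and $\log_2N\sim\ell$, Lemma 1 gives
$$G_N(t)\le-cN^\alpha L^{k-2}\ell^{-\sigma}+O(N^\alpha L^{k-2-\eta}).$$
As $\sigma\le1$, this implies (10). The Proposition, and with it Theorems 1 and 2, is proved. ∎
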